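\documentclass{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\w}{\widetilde}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\PW}{PW}
\DeclareMathOperator{\VDM}{VDM}

\begin{document}

\title[A lower bound for Widom factors and applications]
{A lower bound for the Widom factors of a compact set and the necessity of the Parreau--Widom condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the norms of the Chebyshev polynomials of a regular compact set $K$ in the plane. The main result states that the geometric means of the Widom factors of $K$ are asymptotically at least $\exp(\PW(K)/2)$, where $\PW(K)$ is the sum of the critical values of the Green function. On the real line the bound can be doubled, and equality then occurs. As a first application, a regular compact subset of the line has bounded Widom factors if and only if it is a Parreau--Widom set. The necessity of this condition was known under a hypothesis of rational independence, by a theorem of Christiansen, Simon, Yuditskii and Zinchenko.

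We next show that, when the condition fails, the Widom factors can stay bounded only along sets of degrees of Banach density zero. Lastly, we prove that they are unbounded for every real compact set of positive capacity and measure zero, and that for the middle-thirds Cantor set their geometric means grow at least like $N^{0.29}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Definition of the Widom factors and of the Parreau--Widom sum}

Let $K\subset\C$ be a compact set of positive logarithmic capacity $\capa K$. We write $\|\cdot\|_K$ for the uniform norm on $K$ and $\mu_K$ for the equilibrium measure. Let $\Omega$ be the unbounded component of $\C\setminus K$, and let $g=g_K$ be its Green function with pole at infinity, extended by $0$ outside $\Omega$. The set $K$ is {\em regular} if $g$ is continuous on $\C$.

\begin{definition}
For $n\geq0$, the {\em Widom factors} of $K$ are
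\begin{equation*}
W_n(K)=\min_P\frac{\|P\|_K}{(\capa K)^n}\,,
\qquad
\w W_n(K)=\min_P\frac{\|P\|_{L^2(\mu_K)}}{(\capa K)^n}\,,
\end{equation*}
where $P$ runs over the monic polynomials of degree $n$. The {\em Parreau--Widom sum} of $K$ is
\begin{equation*}
\PW(K)=\sum_{c\in\Omega,\ \partial g(c)=0}g(c)\;\in\;[0,+\infty]\,,
\end{equation*}
the zeros of the holomorphic function $\partial g=\partial g/\partial z$ being counted with multiplicity. A regular compact set with $\PW(K)<\infty$ is a {\em Parreau--Widom set}.
\end{definition}

The first minimum is attained by the Chebyshev polynomial of $K$, and the second by the monic orthogonal polynomial of $\mu_K$. One has $1\leq\w W_n\leq W_n$ and $W_n^{1/n}\to1$. A basic question, which goes back to Widom's work on systems of curves~\cite{widom}, is to decide for which sets $W_n$ is bounded. Such a bound is called a {\em Totik--Widom bound}. Christiansen, Simon and Zinchenko~\cite{csz} proved that every Parreau--Widom set $K\subset\R$ satisfies
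\begin{equation}\label{upper}
W_n(K)\;\leq\;2\exp\left(\PW(K)\right)
\qquad\mbox{for all }n\geq0\,.
\end{equation}

This paper is about the converse, which was left open in~\cite{csz,csyz}: {\em does a Totik--Widom bound force the Parreau--Widom condition? In particular, can it hold for a real set of measure zero, such as the middle-thirds Cantor set?} See also the survey~\cite{review} and the list of problems~\cite{ag}.

The closest earlier result that we know is due to Christiansen, Simon, Yuditskii and Zinchenko~\cite{csyz}. They proved the converse for the regular sets $K\subset\R$ that have a {\em canonical generator}. This means that, whenever $K$ is split into disjoint nonempty compact pieces, the equilibrium masses of the pieces are linearly independent over the rationals. The hypothesis fails for the Cantor set, whose two halves have the same mass. Some special Cantor-type sets were also known to have unbounded Widom factors~\cite{gh}. General lower bounds include Schiefermayr's inequality $W_n\geq2$ for $K\subset\R$ and $n\geq1$~\cite{schief}, and Totik's theorem that $W_n\to1$ is possible only when $\Omega\cup\{\infty\}$ is simply connected~\cite{totik}.

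\subsection{Main result and a first application}

We prove the converse for all regular sets, real or not, in a quantitative form.

\begin{theorem}\label{main}
For every regular compact set $K\subset\C$,
\begin{equation}\label{mainplane}
\liminf_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\log\w W_n(K)
\;\geq\;\frac12\PW(K)\,,
\end{equation}
and so the same holds with $W_n$ in place of $\w W_n$. If moreover $K\subset\R$, then
\begin{equation}\label{mainline}
\liminf_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\log W_n(K)
\;\geq\;\log2+\frac12\PW(K)\,.
\end{equation}
\end{theorem}

The value $\PW(K)=+\infty$ is allowed. The constants cannot be improved: equality holds in~(\ref{mainline}) for every union of two intervals of the same length (Section~\ref{examples}). Together with~(\ref{upper}), the theorem gives at once the following characterization.

\begin{corollary}\label{equivalence}
A regular compact set $K\subset\C$ with bounded Widom factors is a Parreau--Widom set. For a regular compact set $K\subset\R$,
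\begin{equation*}
\sup_nW_n(K)<\infty
\iff
\sup_n\w W_n(K)<\infty
\iff
\PW(K)<\infty\,,
\end{equation*}
and more precisely
\begin{equation*}
2\,e^{\PW(K)/2}\;\leq\;\limsup_{n\to\infty}W_n(K)\;\leq\;2\,e^{\PW(K)}\,.
\end{equation*}
\end{corollary}

For sets that do not lie on a line, we prove only the necessity of the Parreau--Widom condition; its sufficiency is not studied here.

\subsection{On the degrees along which the Widom factors stay bounded}

The condition $\PW(K)=\infty$ does not imply that $W_n(K)\to\infty$, as the Julia sets of Section~\ref{examples} show. However, the exceptional degrees are always rare. Recall that the upper Banach density of $A\subset\N$ is
\begin{equation*}
\limsup_{\ell\to\infty}\ \max_{M\geq0}\ \frac{\#\left(A\cap[M,M+\ell)\right)}{\ell}\,.
\end{equation*}

\begin{theorem}\label{density}
Let $K\subset\C$ be a regular compact set with $\PW(K)=\infty$. Then for every $C>0$, the set $\{n\geq0:\,W_n(K)\leq C\}$ has upper Banach density zero.
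\end{theorem}

On the line there is thus a dichotomy for regular sets: either all the Widom factors are bounded, or they tend to infinity along a set of degrees of density one.

\subsection{On the compact sets of small dimension}

For thin sets we can give a rate of growth, and regularity is no longer needed. The dyadic squares of generation $k$ are the translates of $[0,2^{-k})^2$ by the lattice $2^{-k}\Z^2$. We denote by $Q_k(K)$ the number of those that meet $K$.

\begin{theorem}\label{thin}
Let $K\subset\C$ be a compact set of positive capacity. Assume that $Q_k(K)\leq A\,2^{ks}$ for all large $k$, where $A>0$ and $0<s\leq1$. Then
\begin{equation*}
\liminf_{N\to\infty}\;
N^{-\frac12\left(\frac1s-1\right)}
\left(\prod_{n=0}^{N-1}\w W_n(K)\right)^{1/N}
\;\geq\;
c_s\left(\frac{\capa K}{A^{1/s}}\right)^{1/2},
\end{equation*}
where $c_s>0$ depends only on $s$.
\end{theorem}

\begin{corollary}\label{cantor}
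If $K\subset\R$ is a compact set of positive capacity and Lebesgue measure zero, then the geometric means of $\w W_0(K),\ldots,\w W_{N-1}(K)$ tend to infinity. For the middle-thirds Cantor set, there is $c>0$ such that for all $N\geq1$,
\begin{equation*}
\max_{n<N}W_n\;\geq\;\left(\prod_{n=0}^{N-1}\w W_n\right)^{1/N}\geq\;c\,N^{\kappa}\,,
\qquad
\kappa=\frac{\log_23-1}{2}=0.292\ldots
\end{equation*}
\end{corollary}

Andrievskii~\cite{andr} proved that $W_n=O(n^b)$ for some $b$ on every uniformly perfect subset of $\R$. Powers of $N$ are therefore the right scale for the Cantor set. We do not claim that $\kappa$ is the exact exponent.

\subsection{Leja sections and Widom factors}

Our method has some resemblance to Irigoyen's treatment~\cite{irigoyen} of the Lagrange polynomials of Leja points for the unit disk. By the structure theorem of Bia\l as-Cie\.z and Calvi~\cite{bc}, the binary digits of $n$ split the first $n$ Leja points into rotated sets of roots of unity. Irigoyen computes the Lagrange polynomials block by block, their denominators being explicit on each block. He also evaluates Vandermonde determinants by replacing monomials with suitable monic polynomials. On the disk, the $n$th Leja polynomial has norm $2^{\sigma(n)}$, where $\sigma(n)$ is the sum of the binary digits of $n$. This is an erratic function of $n$, but its product over all $n<N=2^p$ is the modulus $N^{N/2}$ of the Vandermonde determinant of one complete block.

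The Widom factors also depend on the arithmetic of $n$, and this is the reason for the independence hypothesis in~\cite{csyz}. We remove the difficulty by multiplying them over all the degrees below $N$ and comparing the product with the determinant of one block. Our blocks are the fibres of a polynomial $F$ of degree $N$, which plays the role of $z^N$. The product of their Lagrange denominators is still explicit, and it displays the critical values of $F$. For Theorem~\ref{thin}, the nodes are instead distributed by a dyadic decomposition with carries. The numerical bound of~\cite{irigoyen} is not needed. The other tools are classical, apart from one sumset theorem, and are credited where they occur.

\section{Reminders and preliminary results}

\subsection{Reminders}

The facts of potential theory recalled here can be found in~\cite{ransford}. The measure $\mu_K$ is the harmonic measure of $\Omega\cup\{\infty\}$ at infinity. It satisfies
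\begin{equation}\label{potential}
\int\log|z-\zeta|\,d\mu_K(\zeta)=g(z)+\log\capa K
\qquad(z\in\Omega)\,,
\end{equation}
and its energy $\iint\log|z-\zeta|\,d\mu_K(z)\,d\mu_K(\zeta)$ equals $\log\capa K$. By Frostman's theorem, the left-hand side of~(\ref{potential}) is at least $\log\capa K$ for all $z\in\C$. With Jensen's inequality, this gives $\w W_n\geq1$. Since a product of monic polynomials is monic,
\begin{equation}\label{submult}
W_{n+m}(K)\;\leq\;W_n(K)\,W_m(K)\,.
\end{equation}

Assume now that $K$ is regular. For every $\varepsilon>0$, the function $g$ has finitely many critical points in $\{g\geq\varepsilon\}$. We call $\varepsilon$ {\em admissible} if it is not a critical value of $g$. In this case the level set
\begin{equation*}
K_\varepsilon=\{z\in\C:\,g(z)\leq\varepsilon\}
\end{equation*}
is a finite union of disjoint closed Jordan domains with analytic boundaries. It is regular, its complement is connected, its Green function is $\max(g-\varepsilon,0)$, and $\capa K_\varepsilon=e^{\varepsilon}\capa K$. In particular, by monotone convergence,
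\begin{equation}\label{pwlevel}
\PW(K_\varepsilon)=\sum_{\partial g(c)=0,\ g(c)>\varepsilon}\left(g(c)-\varepsilon\right)
\;\longrightarrow\;\PW(K)
\qquad\mbox{as }\varepsilon\to0\,.
\end{equation}

\subsection{Preliminary results}

We start with a version in the mean of the Bernstein--Walsh inequality.

\begin{lemma}\label{mean}
Let $K\subset L$ be regular compact sets, with $\C\setminus L$ connected, and let $g=g_K$. Then
\begin{equation*}
\int g\,d\mu_L=\log\frac{\capa L}{\capa K}\,,
\end{equation*}
and every polynomial $P$ of degree at most $n$ satisfies
\begin{equation*}
\int|P|^2e^{-2ng}\,d\mu_L\;\leq\;\int|P|^2\,d\mu_K\,.
\end{equation*}
\end{lemma}

\begin{proof}
The domain $\C\setminus L$ is contained in $\Omega$. The function $g-g_L$ is harmonic on it and at infinity, where its value is $\log(\capa L/\capa K)$. It is continuous up to $\partial L$, where it equals $g$. The first formula follows.

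Let $H$ be the solution of the Dirichlet problem in $\Omega\cup\{\infty\}$ with boundary values $|P|^2$. The function $|P|^2e^{-2ng}$ is subharmonic in $\Omega$, bounded near infinity, and has the same boundary values. Hence it is at most $H$ on $\overline\Omega\supset\partial L$. It remains to observe that
$\int H\,d\mu_L=H(\infty)=\int|P|^2d\mu_K$.
\end{proof}

Next, we check that passing to a level set can only decrease the Widom factors. The last assertion uses the polynomial inverse image of an interval, as in~\cite{schief,csz}.

\begin{lemma}\label{level}
Let $K$ be regular and let $\varepsilon$ be admissible. Then for all $n\geq0$,
\begin{equation*}
\w W_n(K_\varepsilon)\leq\w W_n(K)
\qquad\mbox{and}\qquad
W_n(K_\varepsilon)\leq W_n(K)\,.
\end{equation*}
If $K\subset\R$, then
\begin{equation}\label{half}
W_n(K_\varepsilon)\;\leq\;\frac{1+e^{-2n\varepsilon}}{2}\,W_n(K)\,.
\end{equation}
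\end{lemma}

\begin{proof}
The first inequality is Lemma~\ref{mean} with $L=K_\varepsilon$, because $g=\varepsilon$ on the support of $\mu_{K_\varepsilon}$. The second follows from the Bernstein--Walsh inequality $|P|\leq\|P\|_Ke^{ng}$.

Let $K\subset\R$ and $n\geq1$, the case $n=0$ being trivial. Choose a monic polynomial $T$ of degree $n$ with minimal norm $t=\|T\|_K$. Its coefficients can be taken real, so that $T/t$ maps $K$ into $I=[-1,1]$. The subharmonic function $g_I(T/t)$ vanishes on $K$ and equals $n\log|z|+O(1)$ at infinity. By the maximum principle it is at most $ng$. On the other hand, every $\zeta\in\C$ can be written $\zeta=(v+v^{-1})/2$ with $|v|=\exp g_I(\zeta)$, whence $|\zeta|\leq\cosh g_I(\zeta)$. Therefore $|T|\leq t\cosh(n\varepsilon)$ on $K_\varepsilon$. Dividing by $(e^\varepsilon\capa K)^n$, we get~(\ref{half}).
\end{proof}

We write $\VDM(x_1,\ldots,x_N)=\prod_{j<k}(x_k-x_j)$ for the Vandermonde determinant. The following lemma bounds it by means of one monic polynomial of each degree. Without the weights, this is a familiar step in the theory of the transfinite diameter.

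\begin{lemma}\label{hadamard}
Let $P_n$ be monic of degree $n$ for $0\leq n<N$. For all $x_1,\ldots,x_N\in\C$ and $\gamma_1,\ldots,\gamma_N\geq0$,
\begin{equation*}
|\VDM(x_1,\ldots,x_N)|^2
\;\leq\;
\exp\left(2(N-1)\sum_{k=1}^N\gamma_k\right)
\prod_{n=0}^{N-1}\ \sum_{k=1}^N|P_n(x_k)|^2e^{-2n\gamma_k}\,.
\end{equation*}
\end{lemma}

\begin{proof}
Row operations show that $\VDM(x_1,\ldots,x_N)=\det\left[P_n(x_k)\right]_{n,k}$. Take the factor $e^{(N-1)\gamma_k}$ out of the $k$th column, apply Hadamard's inequality to the rows, and use that $e^{-(N-1)\gamma_k}\leq e^{-n\gamma_k}$.
\end{proof}

Lastly, we compute the determinant of a block. For $F(z)=z^N$ and $|w|=1$, the block is a rotated set of roots of unity and the value is $N^N$.

\begin{lemma}\label{block}
Let $F$ be monic of degree $N\geq1$, and let $c_1,\ldots,c_{N-1}$ be the zeros of $F'$. If $x_1,\ldots,x_N$ are the zeros of $F-w$, all zeros being listed with multiplicity, then
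\begin{equation*}
|\VDM(x_1,\ldots,x_N)|^2\;=\;N^N\prod_{j=1}^{N-1}|F(c_j)-w|\,.
\end{equation*}
\end{lemma}

\begin{proof}
The denominator $\prod_{i\neq k}(x_k-x_i)$ of the $k$th Lagrange polynomial of the block equals $F'(x_k)=N\prod_j(x_k-c_j)$. Multiply the moduli over $k$, and note that $\prod_k|c_j-x_k|=|F(c_j)-w|$.
\end{proof}

\section{Proof of Theorem~\ref{main} for the level sets}

\subsection{An inequality for a single polynomial}

The essential step is the following estimate, which holds in every degree.

\begin{proposition}\label{key}
Let $K$ be a regular compact set and let $F$ be a monic polynomial of degree $N\geq1$, with critical points $c_1,\ldots,c_{N-1}$. Then
\begin{equation*}
\sum_{j=1}^{N-1}\log^+\frac{|F(c_j)|}{\|F\|_K}
\;\leq\;
2\sum_{n=0}^{N-1}\log\w W_n(K)
+(N-1)\log\frac{\|F\|_K}{(\capa K)^N}\,.
\end{equation*}
\end{proposition}

\begin{proof}
Set $R=\|F\|_K$ and $\Delta=\log\left(R/(\capa K)^N\right)$, and denote by $S$ the sum on the left-hand side. The set $L=\{|F|\leq R\}$ contains $K$, is regular and has a connected complement. Its Green function is $N^{-1}\log^+(|F|/R)$, and its capacity is $R^{1/N}$.

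For $\theta\in[0,2\pi]$, let $x_1,\ldots,x_N$ be the zeros of $F-Re^{i\theta}$. We denote by $\langle\,\cdot\,\rangle$ the mean value over $\theta$. We have
\begin{equation}\label{jensen}
\left\langle\log|F(z)-Re^{i\theta}|\right\rangle=\log\max\left(|F(z)|,R\right)
\qquad(z\in\C)\,.
\end{equation}
Taking Laplacians in~(\ref{jensen}), we find that for every continuous function $\varphi$,
\begin{equation}\label{fibres}
\left\langle\sum_{k=1}^N\varphi(x_k)\right\rangle=N\int\varphi\,d\mu_L\,.
\end{equation}
Lemma~\ref{block} and~(\ref{jensen}) give
\begin{equation}\label{exact}
\left\langle\log|\VDM(x_1,\ldots,x_N)|^2\right\rangle
=N\log N+(N-1)\log R+S\,.
\end{equation}

Now let $P_n$ be the monic orthogonal polynomials of $\mu_K$. By~(\ref{fibres}) and Lemma~\ref{mean},
\begin{equation*}
\left\langle\sum_{k=1}^Ng(x_k)\right\rangle=\Delta\,,
\qquad
\left\langle\sum_{k=1}^N|P_n(x_k)|^2e^{-2ng(x_k)}\right\rangle
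\leq N\,\w W_n(K)^2(\capa K)^{2n}\,.
\end{equation*}
We apply Lemma~\ref{hadamard} with $\gamma_k=g(x_k)$, take logarithms and average over $\theta$. By the concavity of the logarithm,
\begin{align*}
\left\langle\log|\VDM(x_1,\ldots,x_N)|^2\right\rangle
\;\leq\;{}&2(N-1)\Delta+N\log N\\
&+N(N-1)\log\capa K+2\sum_{n=0}^{N-1}\log\w W_n(K)\,.
\end{align*}
Compare this with~(\ref{exact}). The terms $N\log N$ cancel, and
\begin{equation*}
(N-1)\log R=(N-1)\Delta+N(N-1)\log\capa K\,.
\end{equation*}
What remains is the required inequality.
\end{proof}

\subsection{The choice of the polynomial}

We need polynomials $F$ for which the last term in Proposition~\ref{key} is negligible and whose critical points follow those of $g$. On a level set they exist for many degrees. The construction is a variant of the Faber-type polynomials used by Widom~\cite{widom}. An infinite subset of $\N$ has {\em bounded gaps} if the differences between its consecutive elements are bounded.

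\begin{lemma}\label{faber}
Let $K$ be regular, let $\varepsilon$ be admissible and let $\eta>0$. There is an infinite set $\mathcal G\subset\N$ with bounded gaps and, for each $N\in\mathcal G$, a monic polynomial $F_N$ of degree $N$ such that
\begin{equation}\label{approx}
\bigl|\,\log|F_N(z)|-Ng(z)-N\log\capa K\,\bigr|\;\leq\;\eta
\qquad\mbox{whenever }g(z)\geq\varepsilon\,.
\end{equation}
In particular, by the maximum principle,
\begin{equation}\label{norm}
\left|\log\frac{\|F_N\|_{K_\varepsilon}}{(\capa K_\varepsilon)^N}\right|\leq\eta
\qquad\mbox{and}\qquad
W_N(K_\varepsilon)\leq e^\eta\,.
\end{equation}
\end{lemma}

\begin{proof}
Fix admissible numbers $\varepsilon_1<\varepsilon_2<\varepsilon$. Let $D_1,\ldots,D_q$ be the components of $K_{\varepsilon_1}$. Choose $a_i\in D_i$ and set $\omega_i=\mu_K(D_i)$, so that $\sum_i\omega_i=1$. For $0<\delta<1/(2q)$, let $\mathcal G$ be the set of the $N\geq1$ for which
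\begin{equation*}
N\omega_i=k_i+\delta_i
\qquad\mbox{with }k_i\in\Z\mbox{ and }|\delta_i|\leq\delta\,,\quad i=1,\ldots,q\,.
\end{equation*}
This set is infinite and has bounded gaps, because every orbit of a rotation of a torus is uniformly recurrent. For $N\in\mathcal G$, the number $\sum_i\delta_i$ is an integer of modulus less than $1$. Hence $\sum_i\delta_i=0$ and $\sum_ik_i=N$.

For $z\notin K_{\varepsilon_1}$, define
\begin{equation*}
f(z)=\prod_{i=1}^q(z-a_i)^{k_i}
\exp\left(N\sum_{i=1}^q\int_{D_i}\log\frac{z-\zeta}{z-a_i}\,d\mu_K(\zeta)\right).
\end{equation*}
Each logarithm is the branch that vanishes at infinity. It is holomorphic outside $D_i$, since $\zeta$ and $a_i$ lie in this closed Jordan domain. Thus $f$ is holomorphic outside $K_{\varepsilon_1}$, and $f(z)=z^N(1+O(1/z))$ at infinity. By~(\ref{potential}),
\begin{equation*}
\log|f(z)|=Ng(z)+N\log\capa K-\sum_{i=1}^q\delta_i\log\left|\frac{z-a_i}{z-a_1}\right|.
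\end{equation*}
The last sum has modulus at most $C\delta$ on $\{g\geq\varepsilon_2\}$, where $C$ depends neither on $N$ nor on $\delta$. We fix $\delta$ so that $C\delta\leq\eta/2$.

Let $F_N$ be the polynomial part of the Laurent expansion of $f$ at infinity. It is monic of degree $N$. If $g(z)\geq\varepsilon$, Cauchy's formula gives
\begin{equation*}
|F_N(z)-f(z)|
=\frac1{2\pi}\left|\int_{\{g=\varepsilon_2\}}\frac{f(\zeta)}{\zeta-z}\,d\zeta\right|
\;\leq\;C'\,e^{N\varepsilon_2}(\capa K)^N\,,
\end{equation*}
with $C'$ independent of $N$ and $z$. Consequently $F_N/f-1=O\left(e^{-N(\varepsilon-\varepsilon_2)}\right)$ uniformly on $\{g\geq\varepsilon\}$. After finitely many elements are removed from $\mathcal G$, we obtain~(\ref{approx}).
\end{proof}

\subsection{The estimate for a level set}

\begin{proposition}\label{special}
If $K$ is regular and $\varepsilon$ is admissible, then
\begin{equation*}
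\liminf_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\log\w W_n(K_\varepsilon)
\;\geq\;\frac12\PW(K_\varepsilon)\,.
\end{equation*}
\end{proposition}

\begin{proof}
Fix $\eta>0$, and take $\mathcal G$ and $F_N$ from Lemma~\ref{faber}. By~(\ref{approx}) and~(\ref{norm}), the functions
\begin{equation*}
u_N=\frac1N\log\frac{|F_N|}{\|F_N\|_{K_\varepsilon}}
\end{equation*}
are harmonic on $\{g>\varepsilon\}$, and converge uniformly there to $g-\varepsilon$ as $N\to\infty$ in $\mathcal G$. Hence $F_N'/(NF_N)=2\,\partial u_N$ converges to $2\,\partial g$ locally uniformly on this set.

Let $c$ be a zero of $\partial g$ of multiplicity $m$, with $g(c)>\varepsilon$. By Hurwitz's theorem, $m$ zeros of $F_N'$ converge to $c$, and the values of $u_N$ at these zeros converge to $g(c)-\varepsilon$. There are finitely many such points $c$, and the other critical points of $F_N$ contribute nonnegative terms to the sum below. Therefore
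\begin{equation*}
\liminf_{N\to\infty,\ N\in\mathcal G}\ \frac1N\sum_{F_N'(c')=0}\log^+\frac{|F_N(c')|}{\|F_N\|_{K_\varepsilon}}
\;\geq\;\PW(K_\varepsilon)\,.
\end{equation*}
We apply Proposition~\ref{key} to $K_\varepsilon$ and $F_N$. In view of~(\ref{norm}), it gives
\begin{equation*}
\liminf_{N\to\infty,\ N\in\mathcal G}\ \frac2N\sum_{n=0}^{N-1}\log\w W_n(K_\varepsilon)
\;\geq\;\PW(K_\varepsilon)-\eta\,.
\end{equation*}
The terms of the sum are nonnegative and $\mathcal G$ has bounded gaps, so the restriction $N\in\mathcal G$ can be dropped. Since $\eta$ is arbitrary, the proposition follows.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{density} in the general case}

\subsection{Proof of Theorem~\ref{main}}

Let $\varepsilon$ be admissible. By Lemma~\ref{level} and Proposition~\ref{special}, the left-hand side of~(\ref{mainplane}) is at least $\PW(K_\varepsilon)/2$. If $K\subset\R$, then~(\ref{half}) gives
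\begin{equation*}
\log W_n(K)\;\geq\;\log2+\log\w W_n(K_\varepsilon)-e^{-2n\varepsilon}\,.
\end{equation*}
The last term is summable in $n$, so the left-hand side of~(\ref{mainline}) is at least $\log2+\PW(K_\varepsilon)/2$. In both cases we conclude by letting $\varepsilon\to0$ and using~(\ref{pwlevel}).
\qed

\subsection{Proof of Theorem~\ref{density}}

We use the sumset theorem of Jin~\cite{jin}: {\em if $A,B\subset\N$ have positive upper Banach density, then there is an integer $r\geq0$ such that $A+B+\{0,\ldots,r\}$ contains arbitrarily long intervals of integers.}

Suppose that $A=\{n:\,W_n(K)\leq C\}$ has positive upper Banach density, and let $r$ be given by Jin's theorem with $B=A$. By~(\ref{submult}),
\begin{equation*}
W_m(K)\;\leq\;C_1:=C^2\max_{0\leq j\leq r}W_j(K)
\end{equation*}
for all $m$ in the set $E=A+A+\{0,\ldots,r\}$.

Fix an admissible $\varepsilon$, and let $\mathcal G$ be given by Lemma~\ref{faber} with $\eta=1$. Choose a finite interval $J\subset E$ that is longer than all the gaps of $\mathcal G$. For every large $n$, the interval $n-J$ meets $\mathcal G$. We can thus write $n=m+N$ with $m\in J$ and $N\in\mathcal G$. Then~(\ref{submult}), Lemma~\ref{level} and~(\ref{norm}) yield
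\begin{equation*}
\w W_n(K_\varepsilon)\;\leq\;W_m(K_\varepsilon)\,W_N(K_\varepsilon)\;\leq\;e\,C_1\,.
\end{equation*}
Proposition~\ref{special} now gives $\PW(K_\varepsilon)\leq2\log(eC_1)$. The constant $C_1$ does not depend on $\varepsilon$, so $\PW(K)<\infty$ by~(\ref{pwlevel}). This contradicts the hypothesis.
\qed

\section{On the case of compact sets of small dimension}

In this section $K$ is any compact set of positive capacity. We cut its equilibrium measure into $N$ parts of equal mass and draw one node from each part. This device is known in discrepancy theory as jittered sampling.

\begin{lemma}\label{jitter}
Assume that $\mu_K=\frac1N\sum_{j=1}^N\nu_j$, where each $\nu_j$ is a probability measure carried by a set of diameter at most $d_j$. Then
\begin{equation*}
\prod_{n=0}^{N-1}\w W_n(K)^2\;\geq\;\prod_{j=1}^N\frac{\capa K}{N\,d_j}\,.
\end{equation*}
\end{lemma}

\begin{proof}
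Let $x_1,\ldots,x_N$ be independent random points with laws $\nu_1,\ldots,\nu_N$, and set $I(\nu,\nu')=\iint\log|z-\zeta|\,d\nu(z)\,d\nu'(\zeta)$. All the numbers $I(\nu_j,\nu_k)$ are finite, because $\nu_j\leq N\mu_K$. Since $I(\nu_j,\nu_j)\leq\log d_j$, we have
\begin{equation*}
{\mathbb E}\log|\VDM(x_1,\ldots,x_N)|^2
=\sum_{j\neq k}I(\nu_j,\nu_k)
\;\geq\;N^2\log\capa K-\sum_{j=1}^N\log d_j\,.
\end{equation*}
On the other hand, apply Lemma~\ref{hadamard} with $\gamma_k=0$ and with the monic orthogonal polynomials $P_n$ of $\mu_K$. We have ${\mathbb E}\sum_k|P_n(x_k)|^2=N\int|P_n|^2d\mu_K$. By the concavity of the logarithm, the same expectation is therefore at most
\begin{equation*}
N\log N+N(N-1)\log\capa K+2\sum_{n=0}^{N-1}\log\w W_n(K)\,.
\end{equation*}
The lemma follows from these two estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thin}]
Assume that $Q_k(K)\leq A2^{ks}$ for all $k\geq k_0$. Let $p$ be the largest integer with $A2^{ps}\leq N$, where $N$ is so large that $p\geq k_0$. Note that
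\begin{equation}\label{choicep}
2^{-p}<2\,(A/N)^{1/s}\,.
\end{equation}

We cut $\mu_K$ into pieces of mass $1/N$ by the following procedure. At the start, each square of generation $p$ holds the restriction of $\mu_K$ to that square. We then treat the generations $k=p,p-1,\ldots,k_0$ in turn. A square of generation $k$ that holds a measure $\tau$ of mass $m>0$ releases $\lfloor Nm\rfloor$ pieces, each equal to $\tau/(Nm)$. The rest of $\tau$ has mass less than $1/N$ and is carried to the parent square, which holds the sum of what it receives. Only the squares that meet $K$ hold any mass. So, once generation $k$ has been treated, the mass not yet released is a multiple of $1/N$ that does not exceed $A2^{ks}/N$. After generation $k_0$, we divide what is left into equal pieces of mass $1/N$. We call these last pieces exceptional; there are at most $A2^{k_0s}$ of them.

We have obtained $N$ pieces $\nu_j/N$ whose sum is $\mu_K$. Let $k(j)$ be the generation at which the $j$th piece was released, with $k(j)=k_0$ for the exceptional ones. For $k_0<k\leq p$, at most $A2^{ks}$ pieces satisfy $k(j)<k$. Hence
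\begin{equation}\label{carries}
\sum_{j=1}^N\left(p-k(j)\right)
=\sum_{k=k_0+1}^p\#\{j:\,k(j)<k\}
\;\leq\;\frac{A2^{ps}}{1-2^{-s}}
\;\leq\;\frac{N}{1-2^{-s}}\,.
\end{equation}
In Lemma~\ref{jitter} we can take $d_j=\sqrt2\cdot2^{-k(j)}$, except for the exceptional pieces, for which we take the diameter of $K$. Their number is bounded independently of $N$, so~(\ref{choicep}) and~(\ref{carries}) give
\begin{equation*}
\frac1N\sum_{j=1}^N\log d_j
\;\leq\;\frac1s\log\frac AN+\left(\frac32+\frac1{1-2^{-s}}\right)\log2+O\left(\frac1N\right).
\end{equation*}
Lemma~\ref{jitter} then proves the theorem, with $c_s^2=2^{-3/2-1/(1-2^{-s})}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cantor}]
Let $K\subset\R$. The union of the dyadic intervals of generation $k$ that meet $K$ decreases to $K$ as $k\to\infty$. Thus $2^{-k}Q_k(K)$ tends to the Lebesgue measure of $K$. If this measure is zero, Theorem~\ref{thin} applies with $s=1$ and with every $A>0$, which proves the first assertion.

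The middle-thirds Cantor set has positive capacity. For every $j$ it is covered by $2^j$ intervals of length $3^{-j}$, so it satisfies the hypothesis of Theorem~\ref{thin} with $s=1/\log_23$. This gives the second assertion for large $N$. For the remaining values of $N$, we decrease $c$ and use that $\w W_n\geq1$.
\end{proof}

\section{On the sharpness of the estimates}\label{examples}

\subsection{The case of two intervals}

Let $0<a<1$ and $K=[-1,-a]\cup[a,1]$. This set is the inverse image of $[-1,1]$ under $q(z)=(2z^2-1-a^2)/(1-a^2)$. Hence $(\capa K)^2=(1-a^2)/4$, the only critical point of $g$ is the origin, and
\begin{equation*}
\PW(K)=g(0)=\frac12\log\frac{1+a}{1-a}\,.
\end{equation*}
This number takes every positive value as $a$ varies. Composing the classical Chebyshev polynomials with $q$ shows that $W_n(K)\leq2$ for even $n$. For odd $n$, we have $W_n(K)\leq2e^{\PW(K)}$ by~(\ref{upper}). It follows from~(\ref{mainline}) that
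\begin{equation*}
\lim_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\log W_n(K)=\log2+\frac12\PW(K)\,.
\end{equation*}
Moreover, for $0<\varepsilon<g(0)$, the estimate~(\ref{half}) gives
\begin{equation*}
\limsup_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\log W_n(K_\varepsilon)
\;\leq\;\frac12\PW(K_\varepsilon)+\frac\varepsilon2\,.
\end{equation*}
So the factor $1/2$ in~(\ref{mainplane}) cannot be increased, and no positive constant can be added to its right-hand side, even with $W_n$ in place of $\w W_n$.

\subsection{The case of quadratic Julia sets}

In this classical example the binary digits of the degree reappear, as they do for the Leja sections of the disk. Let $\beta\geq3$, $f(z)=z^2-\beta^2+\beta$ and $\gamma=\sqrt{\beta^2-2\beta}>1$. Then $f^{-1}([-\beta,\beta])=[-\beta,-\gamma]\cup[\gamma,\beta]$. The Julia set of $f$ is
\begin{equation*}
K=\bigcap_{j\geq0}f^{-j}\left([-\beta,\beta]\right)\subset\R\,.
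\end{equation*}
It is regular and has capacity $1$ (see~\cite[Section~6.5]{ransford}).

The $p$th iterate $f^{\circ p}$ is monic of degree $2^p$ and is bounded by $\beta$ on $K$. If $n=2^{p_1}+\cdots+2^{p_m}$ is the binary decomposition of $n$, the product $f^{\circ p_1}\cdots f^{\circ p_m}$ is monic of degree $n$. Hence
\begin{equation}\label{digits}
W_n(K)\;\leq\;\beta^{\sigma(n)}\,.
\end{equation}
On the other hand, $|f'|\geq2\gamma$ on the two intervals above. So $K$ is covered by $2^j$ intervals of length at most $2\beta(2\gamma)^{-j}$, and Theorem~\ref{thin} applies with $1/s=1+\log_2\gamma$. For $N=2^p$, the mean value of $\sigma(n)$ over $n<N$ is $p/2$, and we obtain
\begin{equation*}
c\,N^{\frac12\log_2\gamma}
\;\leq\;\left(\prod_{n=0}^{N-1}W_n(K)\right)^{1/N}
\leq\;N^{\frac12\log_2\beta}
\end{equation*}
with a constant $c>0$ that depends only on $\beta$.

Since $\beta/\gamma\to1$ as $\beta\to\infty$, the exponent in Theorem~\ref{thin} is optimal on these sets up to an additive error that tends to $0$ with $s$. Finally, $\PW(K)=\infty$ by~(\ref{upper}), whereas $W_{2^p}(K)\leq\beta$ for all $p$ by~(\ref{digits}). Thus the set of degrees in Theorem~\ref{density} can be infinite.

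\end{document}
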